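\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\eq}{\operatorname{eq}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Alg}{\mathit{Alg}}
\newcommand{\Reduce}{\textnormal{\textsc{Reduce}}}
\newcommand{\Batch}{\textnormal{\textsc{Batch}}}
\newcommand{\Global}{\textnormal{\textsc{Global}}}
\newcommand{\Local}{\textnormal{\textsc{Local}}}

\title{Competitive Interactive Proof Systems for UNSAT\\ beyond Davis-Putnam}
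\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Certificates of unsatisfiability can be exponentially longer than the formula, which is a problem for a weak client that delegates SAT solving to a server. Interactive proofs remove the need to read them. Czerner, Esparza, Krasotin and Krauss call an interactive protocol \emph{competitive} with an algorithm if its prover is only a polynomial factor slower than that algorithm. They construct such a protocol for a variant of the Davis-Putnam procedure, and leave DPLL and conflict-driven clause learning (CDCL) open.

We make two contributions. First, we give a competitive protocol with a polynomial-time verifier for every algorithm that runs in polynomially many rounds, each consisting of a fast parallel step and of possibly exponentially many independent tasks that need polynomial space and time $n^{\Oh(\log n)}$. This covers DPLL, Davis-Putnam with removal of duplicates, level-saturation resolution, and cube-and-conquer with CDCL workers that respect these bounds. Second, for every sequential algorithm with time $T$ and memory $S$, including every deterministic CDCL solver, we give a protocol with prover time $T$ and verifier time $S\cdot 2^{\Oh(\sqrt{\log T})}$, both up to polylogarithmic factors. The corresponding bounds of Chen, Hong, Kalai and Xi (2026) are $\poly(T)$ and $\poly(S,2^{\sqrt{\log T}})$.

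The protocols have one prover and use no cryptographic assumptions. A polynomial-time verifier for unrestricted CDCL remains open.
\end{abstract}

\section{Introduction}

The user of a SAT solver should not have to take its answer on trust. For a satisfiable formula the solver can exhibit an assignment. For an unsatisfiable one it usually emits a refutation, which may be exponentially longer than the formula. So a client that hands a formula to a powerful server may be unable even to read the certificate that comes back.

Interactive proofs offer a way out. Since $\mathsf{IP}=\mathsf{PSPACE}$~\cite{LFKN92,Sha92}, a Prover can convince a randomised polynomial-time Verifier that a formula is unsatisfiable. However, the classical Provers go through the whole truth table, no matter how easy the formula is for the solver. Couillard, Czerner, Esparza and Majumdar~\cite{CCEM23} showed how to avoid this for BDD-based solvers.

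Czerner, Esparza, Krasotin and Krauss~\cite{CEKK26} call a protocol \emph{competitive} with an algorithm $\Alg$ if, on every input of length $n$, Prover is at most $\poly(n)$ times slower than $\Alg$. Their main theorem derives such a protocol from an arithmetisation that is compatible with all steps of $\Alg$. They find one for a variant of the Davis-Putnam procedure that never removes duplicate clauses, and ask whether other forms of resolution, DPLL and CDCL can be treated as well. Arbitrary refutations have since been certified with two provers that cannot communicate~\cite{CKPE26}, and under cryptographic assumptions~\cite{Kat26}. We stay in the original model, with one Prover and soundness against unbounded cheating.

In this paper we replace the search for a compatible arithmetisation by a condition on the shape of the computation. We consider algorithms whose memory is a list of records, and which work in rounds. In each round a fast parallel program rearranges the records, and then a sequential program processes each record on its own. Our main result, Theorem~\ref{thm:main}, gives a protocol for every such algorithm. It has two consequences.
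\begin{enumerate}
\item If the number of rounds and the size of a record are polynomial, and no record is processed for more than $n^{\Oh(\log n)}$ steps in a round, then Prover is competitive and Verifier is polynomial. The total time and memory may be exponential. This answers the question of~\cite{CEKK26} for DPLL with any polynomial-time heuristic that depends on the current branch, and for two further resolution procedures. It also covers cube-and-conquer with CDCL workers that respect these bounds.
\item For \emph{every} sequential algorithm with time $T$ and memory $S$, Prover needs time $T$ and Verifier time $S\cdot2^{\Oh(\sqrt{\log T})}$, up to polylogarithmic factors. In particular, every deterministic CDCL solver has a competitive Prover.
\end{enumerate}
Our hypothesis is formally incomparable with that of~\cite{CEKK26}, but it holds for the algorithm treated there.

These results should also be compared with general-purpose protocols, of which there are two families. The first, begun by Goldwasser, Kalai and Rothblum~\cite{GKR15}, handles computations of small parallel depth, and has quasi-linear Provers for regular circuits~\cite{CMT12,Tha13}. Our results on plain DPLL and on resolution need only these techniques, applied level by level.

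The second family handles computations in small space. Reingold, Rothblum and Rothblum~\cite{RRR16} obtain Prover time $T^{1+\delta}\poly(S)$ and Verifier time $T^{\delta}\poly(S)$, plus the time to process the input, for every constant $\delta>0$. For polynomial space and $T\le n^{\Oh(\sqrt{\log n/\log\log n})}$, Berger, Goyal, Hong and Kalai~\cite{BGHK25} obtain a polynomial Verifier and Prover time $T\poly(n)$. The current record is due to Chen, Hong, Kalai and Xi~\cite{CHKX26}, with Prover time $\poly(T)$ and Verifier time $\poly(S,2^{\sqrt{\log T}})$. Result~(2) makes their Prover quasi-linear in $T$ and their Verifier linear in $S$. Result~(1) contains the polynomial-Verifier range of both families, and also algorithms whose depth is superpolynomial and whose time is exponential.

The recursion at the centre of our protocol is that of~\cite{CHKX26}. Prover sends a checksum of some intermediate configurations. The shorter computations between them are verified recursively, and the checksum is then tested on a random sample of the computations, again recursively. The use of checksums goes back to~\cite{RRR16}, and the sampling step follows~\cite{RVW13,RR20}. We add two things. First, we arrange that Prover's work in each call is quasi-linear in the number of steps that the call covers, and show that these numbers have a quasi-linear sum. Second, we cut the recursion off as soon as a call concerns only a small fraction of the tasks. The claim of such a call is restated in terms of the true computations and \emph{deferred}. Together, the deferred claims concern at most half of the tasks, so logarithmically many passes settle everything. Without this step the recurrence of~\cite{CHKX26} is superpolynomial for exponentially many tasks of superpolynomial length. (A different way of batching, for protocols that are unambiguous, is given in~\cite{BGHK25}.)

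We do not obtain a polynomial Verifier for arbitrarily long runs of a single CDCL solver. Our results are also asymptotic, and we have not implemented the protocols.

Sections~\ref{sec:prelim} and~\ref{sec:ips} fix notation and recall competitive protocols. Section~\ref{sec:rounds} defines round-based algorithms, and Section~\ref{sec:main} proves the main theorem. Section~\ref{sec:apps} applies it to SAT solvers, and Section~\ref{sec:concl} discusses what is left open.

\section{Preliminaries}\label{sec:prelim}

Formulas are in CNF, $n$ is the length of the input formula $\varphi$, and logarithms are binary.

\paragraph{Machines.}
Sequential programs run on a RAM with words of $w$ bits and constantly many registers. An instruction accesses at most one memory cell, and its effect is computed by a Boolean circuit that can be built in time $\poly(w)$. All running times and memory sizes are $2^{\Oh(w)}$, and $\Ot(\cdot)$ hides factors polynomial in $w$.

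Parallel programs run on a PRAM with the same instructions, concurrent reads and priority writes. A parallel program is \emph{shallow} if, on every input of $b$ bits, it uses $\Ot(b)$ processors and cells and stops after $\Ot(1)$ steps. Sorting, prefix sums and compaction are shallow, and so is the composition of constantly many shallow programs.

\paragraph{Vector circuits.}
A \emph{vector circuit} of dimension $p$ is a straight-line program whose values are functions $\{0,1\}^p\to\{0,1\}$. A gate is an input, a coordinate $x\mapsto x_j$, the pointwise NAND of two earlier gates, or a \emph{flip} $x\mapsto a(x\oplus e_j)$ of an earlier gate $a$, where $e_j$ is the $j$-th unit vector.

\begin{lem}[\cite{Bat68,NS81}]\label{lem:vector}
A shallow program that reads constantly many strings of total length $b$ and outputs one bit is simulated by a vector circuit with $\Ot(1)$ gates and $2^p\in\Ot(b)$. Each string, padded with zeros, is one input gate, and the output is the value of the last gate at $0$. The circuit can be built in time $\Ot(1)$.
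\end{lem}
\begin{proof}
View $\{0,1\}^p$ as a hypercube network, with one processor and one cell at each node. A step in which the nodes compute locally or exchange a word with a neighbour costs $\Ot(1)$ gates. One PRAM step takes $\Oh(p^2)$ such steps~\cite{NS81}: sort the requests by address with the bitonic network~\cite{Bat68}, serve them by a prefix computation, and sort the answers back.
\end{proof}

\paragraph{Tables.}
A \emph{table} is a matrix of bits whose number of rows is a power of two. Rows are numbered from $0$. We write $(X\mid Y)$ for two tables placed side by side, and $Y|_I$ for the rows of $Y$ selected by a list $I$, which may contain repetitions. The \emph{weight} of a table is its number of nonzero rows. The \emph{distance} of two tables is the number of rows in which they differ.

\paragraph{Polynomials.}
We work over the field $\F$ with $2^s$ elements, where $s\in\Theta(w)$. Let $\eq(r,x):=\prod_j(1+r_j+x_j)$. The multilinear extension of $a\colon\{0,1\}^p\to\{0,1\}$ is $\hat a(r):=\sum_x\eq(r,x)a(x)$. For a table $Y$ with $2^p$ rows and $c$ columns, and $r\in\F^p$, we evaluate the extensions of all columns at once:
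\[ \ev_r(Y):=\sum_{i\in\{0,1\}^p}\eq(r,i)\,Y_i\ \in\F^c . \]

A probability is \emph{negligible} if it is $\Ot(1)/|\F|$. Our complete protocol has $2^{\Oh(w)}$ bad events of negligible probability, and we fix $s$ so large that they add up to at most $1/4$. We leave them out of all error bounds until the end. For example, by the Schwartz-Zippel lemma two distinct tables have the same evaluation at a random $r$ with negligible probability.

If $s$ divides $c$, then a row is also a vector in $\F^{c/s}$, so tables can be added and multiplied by $\alpha\in\F$. This multiplication acts on each row as a binary $c\times c$ matrix $A_\alpha$, and hence
\begin{equation}\label{eq:lin}
\ev_r(Y+\alpha Z)=\ev_r(Y)+\ev_r(Z)A_\alpha .
\end{equation}
For $\alpha\ne\beta$ the matrix $A_\alpha-A_\beta=A_{\alpha-\beta}$ is invertible. Therefore, for $\delta,\delta'\in\F^c$,
\begin{equation}\label{eq:one}
\text{if $(\delta,\delta')\ne(0,0)$, then $\delta+\delta'A_\alpha=0$ for at most one $\alpha$.}
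\end{equation}

\begin{lem}[Sumcheck~\cite{LFKN92,Tha13}]\label{lem:sumcheck}
Let $f$ be a sum of constantly many products of at most three multilinear polynomials in $p$ variables. There is a public-coin protocol that turns an assertion $\sum_{x\in\{0,1\}^p}f(x)=v$ into an assertion $f(r)=v'$. If Prover is honest, a true assertion stays true. A false assertion stays false or leads to rejection, except with probability $3p/|\F|$. Verifier needs $\Oh(p)$ field operations. Prover needs $\Oh(2^p)$, given the values of the multilinear polynomials on $\{0,1\}^p$.
\end{lem}

\paragraph{Checksums.}
Fix $d\ge1$, and let $\gamma_i\in\F$ be the element with binary representation $i$. The \emph{checksum} of a table $Y$ with $k$ rows, where $8d\le k\le|\F|$, is
\[ h(Y):=\Big(\sum_{i<k}\gamma_i^{\,j}\,Y_i\Big)_{0\le j<8d}. \]

\begin{lem}\label{lem:checksum}
The map $h$ is $\F$-linear and is computed by a shallow program. Two tables at distance at most $8d$ with the same checksum are equal.
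\end{lem}
\begin{proof}
Linearity is clear, and any $8d$ columns of the Vandermonde matrix $(\gamma_i^{\,j})$ are linearly independent. The checksum consists of the first $8d$ coefficients of the power series $\sum_iY_i/(1-\gamma_i\xi)$ in $\xi$. We add these fractions along a binary tree and invert the denominator by Newton iteration. This takes $\Oh(\log k)$ layers of polynomial multiplications, and multiplication has circuits of quasi-linear size and logarithmic depth~\cite{CK91}.
\end{proof}

\section{Interactive Proof Systems}\label{sec:ips}

In a protocol for UNSAT, Prover and a randomised Verifier share the input $\varphi$ and exchange messages. If $\varphi$ is unsatisfiable, the honest Prover makes Verifier accept with probability $1$. If $\varphi$ is satisfiable, then no Prover, whatever its power, makes Verifier accept with probability above the \emph{soundness error}. We construct protocols with error $1/2$. Repeating them $n$ times in sequence gives the error $2^{-n}$ required in~\cite{CEKK26}.

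\subsection{Competitive interactive protocols}

Let $\Alg$ be an algorithm for UNSAT that takes time $T(\varphi)$. Following~\cite{CEKK26}, a protocol is \emph{competitive with $\Alg$} if Verifier runs in time $\poly(n)$ and the honest Prover in time $\poly(n)\,T(\varphi)$. If only the second condition holds, we speak of a \emph{competitive Prover}. Our honest Provers first run $\Alg$, and give up if $\varphi$ is satisfiable.

\subsection{Claims and reductions}

Verifier has to reason about tables that are too large for it to read.

\begin{defi}
A \emph{claim} about constantly many tables is a statement that a certain shallow program outputs $1$ when given these tables and a string $z$ known to Verifier. The string includes the dimensions of the tables, and $|z|$ is the \emph{length} of the claim. An \emph{evaluation claim} has the form $\ev_r(Y)=v$.

A \emph{reduction} is a public-coin protocol that replaces a claim by new claims, without Verifier reading the tables. If the old claim is true and Prover is honest, then Verifier does not reject and the new claims are true. The reduction has \emph{error} $\varepsilon$ if the following holds for all tables fixed before it starts and for every Prover: if the old claim is false, then with probability at least $1-\varepsilon$ Verifier rejects or some new claim is false.
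\end{defi}

The error bound applies to all tables, not only to those that the honest Prover would use. This will be essential. All our claims use programs from one fixed finite list, so the constants hidden in $\Ot$ do not grow with the recursion.

\section{Round-Based Algorithms}\label{sec:rounds}

\begin{defi}
A \emph{round-based algorithm} consists of a shallow program \Global\ and a sequential program \Local. It is run with parameters $w,N,S,R$, where $N$ is a power of two. Its memory consists of $N$ \emph{records} of $S$ words, and initially holds $\varphi$ followed by zeros. Each of the $R$ \emph{rounds} consists of two macrosteps:
\begin{enumerate}
\item \Global\ is applied to the whole memory.
\item \Local\ is run on every record until it halts, with that record as its only memory.
\end{enumerate}
The run \emph{accepts} if the first bit of the final memory is $1$. The algorithm is \emph{sound} if it accepts no satisfiable formula, for any choice of parameters.

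The \emph{work} $T$ of a run is $RNS$ plus the total number of instructions executed by \Local. Its \emph{latency} is the least $D\ge2$ such that each execution of \Local\ takes at most $DS$ instructions.
\end{defi}

An algorithm that runs out of records, memory or rounds simply does not accept, so small parameters do not harm soundness.

\begin{exa}
A sequential algorithm is a round-based algorithm with $N=R=1$. At the other extreme, a search tree can be explored with one round per level. Then \Local\ expands a node, and \Global\ moves the children into records of their own.
\end{exa}

\section{Constructing Competitive Interactive Protocols for UNSAT}\label{sec:main}

\begin{thm}\label{thm:main}
For every sound round-based algorithm there is a public-coin protocol with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\varphi$ is satisfiable, then Verifier accepts with probability at most $1/2$.
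\item Suppose that $\varphi$ is accepted by a run with $R$ rounds, records of $S$ words, latency $D$ and work $T\le2^w$. Then the honest Prover, given the parameters of the run, makes Verifier accept with probability $1$. Verifier runs in time
\[ V\in\Ot\big(n+R^2\,S\,2^{\Oh(\sqrt{\log D})}\big), \]
and Prover runs in time $\Ot(T+V)$.
\end{enumerate}
\end{thm}

The number of records affects $V$ only through the word size. The core of the proof is a reduction for many sequential computations that run side by side.

\begin{defi}
Let $s$ divide $c$. A function $G\colon\{0,1\}^c\to\{0,1\}^c$ is \emph{checkable} if it can be computed sequentially in time $\Ot(c)$, and a shallow program decides whether $y=G(x)$. Let $X$ be a table with $k$ rows and $c$ columns, and let $t$ be a power of two. The table $\Tr_t(X)$ has $kt$ rows, and lists the \emph{traces} $X_i,G(X_i),\dots,G^{t-1}(X_i)$ one below the other.
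\end{defi}

\begin{prop}\label{prop:trace}
Let $G$ be checkable, let $K,D\ge 1$ be powers of two, and let $2^{-\Oh(w)}\le\varepsilon<1$. For tables $X$ with $K$ rows, an evaluation claim about $\Tr_D(X)$ reduces with error $\varepsilon$ to an evaluation claim about $X$. Verifier runs in time $V'\in\Ot(c\,2^{\Oh(\sqrt{\log D})}/\varepsilon)$, and Prover in time $\Ot(KDc+V')$.
\end{prop}

We first give two auxiliary protocols, then the protocol for Proposition~\ref{prop:trace}, and then its analysis.

\subsection{Auxiliary protocols}

\subsubsection*{Normalising a claim.}
The first protocol is a version of those in~\cite{GKR15,CMT12,Tha13}.

\begin{lem}\label{lem:norm}
Consider a claim of length $\ell$ about tables with $b$ bits in total and at most $c$ columns each. It reduces with negligible error to one evaluation claim for each table. Verifier runs in time $\Ot(\ell+c)$, and Prover in time $\Ot(\ell+b)$.
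\end{lem}
\begin{proof}
Pad the rows of each table to a length that is a power of two, write the table row by row, and apply Lemma~\ref{lem:vector}. Verifier maintains assertions of the form $\hat a(r)=v$ about gates $a$. Initially there is one, saying that the last gate has value $1$ at $0$.

The gates are treated from last to first. If the assertions about $a$ are $\hat a(r_i)=v_i$, Verifier picks random $\beta_i\in\F$ and runs the sumcheck protocol on
\[ \sum_{x\in\{0,1\}^p}\Big(\sum_i\beta_i\eq(r_i,x)\Big)f_a(x)=\sum_i\beta_iv_i . \]
Here $f_a(x)$ is $1+\hat a_1(x)\hat a_2(x)$ for the NAND of $a_1$ and $a_2$, $\hat a_1(x+e_j)$ for a flip of $a_1$, $x_j$ for a coordinate, and $\hat a(x)$ for an input. Since $f_a$ agrees with $a$ on $\{0,1\}^p$, the left side equals $\sum_i\beta_i\hat a(r_i)$. At the final point of the sumcheck, Prover supplies the values of the at most two extensions that occur in $f_a$. Verifier checks that they give the asserted result, and takes them as new assertions in place of those about $a$. If an old assertion was false, then, except with negligible probability, Verifier rejects or a new one is false.

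In the end there is one assertion for each input gate. Verifier checks the one about $z$ itself, in time $\Ot(\ell)$. For a table $Y$, split the point of its assertion into parts $r'',r,r'$, corresponding to the padding, the row index and the column index. The true value at this point is $\eq(r'',0)\sum_j\eq(r',j)\ev_r(Y)_j$. Prover sends $v:=\ev_r(Y)$. Verifier checks that this expression, with $v$ in place of $\ev_r(Y)$, has the asserted value, and outputs the claim $\ev_r(Y)=v$. If the assertion was false, then the check fails or this claim is false.

There are $\Ot(1)$ gates and assertions, and $2^p\in\Ot(\ell+b)$, so the time bounds follow from Lemma~\ref{lem:sumcheck}.
\end{proof}

We call this \emph{normalising} the claim. Normalising a claim about $(X\mid Y)$ gives evaluation claims about $X$ and $Y$ at the same point.

\subsubsection*{Opening a checksum.}
Fix a power of two $\lambda\ge2$, an integer $m\ge1$, and $0<\eta<1$. Let
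\begin{equation}\label{eq:dB}
d:=\lambda\lceil\ln(2/\eta)\rceil,\qquad B:=\text{the least power of two with }B\ge 8md^2/\eta .
\end{equation}
A \emph{sketch} is a triple $(g,r,v)$. A table $Y$ \emph{matches} it if $h(Y)=g$ and $\ev_r(Y)=v$. The sketch is \emph{far} from a table $Y_*$ if no table at distance at most $d$ from $Y_*$ matches it.

The protocol in Table~\ref{tab:open} turns a far sketch into a false claim about a small sample of the rows. It folds the table as in~\cite{RVW13}, with a random alignment as in~\cite{RR20}.

\begin{table}[t]
\caption{Opening a sketch of a table $Y$ with $k>B$ rows.}\label{tab:open}
\medskip
\fbox{\begin{minipage}{0.96\textwidth}
\begin{enumerate}
\item While the current table $Y$ has $k'>B$ rows:
\begin{enumerate}[label=1.\arabic*]
\item Verifier picks $u\in\{0,\dots,k'/2-1\}$ at random. Let $Y^0$ be the upper half of $Y$, and let $Y^1$ be the lower half, rotated by $u$ rows.
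\item Prover sends $g^0:=h(Y^0)$ and $g^1:=h(Y^1)$.
\item The parties normalise ``$Y$ matches the current sketch, $h(Y^0)=g^0$ and $h(Y^1)=g^1$'' as a claim about $(Y^0\mid Y^1)$. This gives claims $\ev_{r'}(Y^0)=v^0$ and $\ev_{r'}(Y^1)=v^1$.
\item Verifier picks $\alpha\in\F\setminus\{0\}$ at random. The new table is $Y^0+\alpha Y^1$, and the new sketch is $(g^0+\alpha g^1,\ r',\ v^0+v^1A_\alpha)$.
\end{enumerate}
\item Prover sends the current table, which has $B$ rows. Verifier rejects unless it matches the current sketch.
\item Verifier draws $B/\lambda$ of its rows independently at random. Each is a linear combination of $k/B$ rows of the original table, and $I$ is the list of all these rows. The output claim says that the $B/\lambda$ combinations have the values sent in step~2.
\end{enumerate}
\end{minipage}}
\end{table}

\begin{lem}\label{lem:open}
For tables with $k$ rows and $c$ columns, where $B<k\le2^m$ and $s$ divides $c$, the protocol of Table~\ref{tab:open} yields a list $I$ of length $k/\lambda$ and a claim about $Y|_I$.
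\begin{enumerate}[label=(\alph*)]
\item If $Y$ matches the sketch and Prover is honest, then Verifier does not reject and the claim is true.
\item If the sketch is far from $Y_*$, then with probability at least $1-\eta$ Verifier rejects or the claim is false for $Y_*|_I$.
\item Verifier runs in time $\Ot(Bc)$, and Prover in time $\Ot(kc)$. Each entry of $I$ can be computed in time $\Ot(1)$ from $\Ot(B)$ random bits that Verifier keeps.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from the linearity of $h$ and from~\eqref{eq:lin}.

\smallskip\noindent\textbf{Part (b).}
We fold $Y_*$ with the same $u$ and $\alpha$, and show that an iteration keeps the sketch far, except with probability $4d^2/B$. Let $g$ be the checksum in the current sketch. By Lemma~\ref{lem:checksum}, at most one table $Y_\dagger$ at distance at most $4d$ from $Y_*$ has checksum $g$. It is determined before $u$ is chosen. At most $4d^2$ pairs consist of a nonzero row in the upper half and a nonzero row in the lower half of $Y_\dagger-Y_*$. Each pair is aligned by exactly one of the $k'/2\ge B$ values of $u$. So, except with probability $4d^2/B$, no pair is aligned, and we assume this.

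Put $\delta^j:=g^j-h(Y_*^j)$ for $j=0,1$, and $Y_*':=Y_*^0+\alpha Y_*^1$. There are two cases.

\emph{Case 1: some $\delta^j$ is not the checksum of a table of weight at most $2d$.}
Suppose that for two values $\alpha\ne\beta$ there are tables $E_\alpha,E_\beta$ of weight at most $d$ with checksums $\delta^0+\alpha\delta^1$ and $\delta^0+\beta\delta^1$. Then $E^1:=(E_\alpha-E_\beta)/(\alpha-\beta)$ and $E^0:=E_\alpha-\alpha E^1$ have weight at most $2d$ and checksums $\delta^1$ and $\delta^0$, a contradiction. So for all but one $\alpha$, no table at distance at most $d$ from $Y_*'$ has the new checksum, and the new sketch is far.

\emph{Case 2: $\delta^j=h(E^j)$ for tables $E^0,E^1$ of weight at most $2d$.}
Let $Z$ be the table with $Z^j=Y_*^j+E^j$. It is determined before step~1.3. The table $Z':=Z^0+\alpha Z^1$ has the new checksum, and its distance from $Y_*'$ is at most $4d$. By Lemma~\ref{lem:checksum}, no other table at distance at most $d$ from $Y_*'$ has this checksum. It therefore suffices to show that $Z'$ does not match the new sketch or has distance more than $d$ from $Y_*'$.
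\begin{itemize}
\item If $Z$ does not match the old sketch, then the claim in step~1.3 is false for $Z$. So Verifier rejects, or $(v^0,v^1)\ne(\ev_{r'}(Z^0),\ev_{r'}(Z^1))$. In the latter case, by~\eqref{eq:lin} and~\eqref{eq:one}, $Z'$ matches the new sketch for at most one $\alpha$.
\item If $Z$ matches the old sketch, then $Z=Y_\dagger$. As the old sketch is far, the weights of $E^0$ and $E^1$ add up to more than $d$. Their nonzero rows are not aligned and $\alpha\ne0$, so $Z'-Y_*'=E^0+\alpha E^1$ has weight more than $d$.
\end{itemize}

There are at most $m$ iterations, so the final sketch is far except with probability $4md^2/B\le\eta/2$. A table that passes step~2 then differs from the folded $Y_*$ in more than $d$ rows. Step~3 misses all of them with probability at most $(1-d/B)^{B/\lambda}\le e^{-d/\lambda}\le\eta/2$.

\smallskip\noindent\textbf{Part (c).}
The claim in step~1.3 has length $\Ot(dc)$, so an iteration costs Verifier $\Ot(dc)$ and Prover $\Ot(k'c)$. Steps~2 and~3 take time $\Ot(Bc)$. A term of one of the linear combinations is specified by choosing a half in each iteration. Its row index and coefficient follow from the values $u$ and $\alpha$ in time $\Ot(1)$. In particular, the output claim is decided by a shallow program.
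\end{proof}

\subsection{Interactive protocol}

We now give the protocol for Proposition~\ref{prop:trace}. Let
\[ L:=\max\{3,\lceil\sqrt{\log D}\,\rceil\},\quad \lambda:=2^L,\quad Q:=\lambda^4,\quad m:=\log(KD)+1,\quad \eta:=\frac{\varepsilon}{Qm}, \]
and define $d$ and $B$ by~\eqref{eq:dB}. Then $D\le\lambda^L$ and $B\in\Ot(\lambda^6/\varepsilon)$.

Table~\ref{tab:prot} describes two procedures. \Batch\ is the reduction that we want. It makes one pass with the recursive procedure \Reduce, and then calls itself on half as many traces. For Verifier, the tables that appear as arguments are only names. It knows their dimensions and the random choices that select their rows.

To defer a claim, we relate the rows of a call to the original traces. Let $X_{\mathrm{top}}$ be the argument of the current call of \Batch. Every call of \Reduce\ has a list of \emph{positions} in $\Tr_D(X_{\mathrm{top}})$, one for each of its rows:
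\begin{itemize}
\item The outermost call has the positions $0,D,2D,\dots$
\item The call in step~4 replaces each position $a$ by $a,\ a+t/\mu,\ \dots,\ a+(\mu-1)t/\mu$.
\item The call in step~6 has the sublist selected by $I$.
\end{itemize}
We write $X^\circ$ for the rows of $\Tr_D(X_{\mathrm{top}})$ at the positions of a call. The $t$ rows starting at any of these positions belong to one trace, so $\Tr_t(X^\circ)$ consists of rows of $\Tr_D(X_{\mathrm{top}})$. For the honest Prover, the argument $X$ of a call equals $X^\circ$. In the soundness proof it need not.

\begin{table}[t]
\caption{The reduction from a claim about traces to a claim about their first rows, with the honest Prover.}\label{tab:prot}
\medskip
\fbox{\begin{minipage}{0.96\textwidth}
$\Batch(X,\Phi)$, where $X$ has $K$ rows and $\Phi$ is a claim about $\Tr_D(X)$:
\begin{enumerate}[label=\Alph*.]
\item Set $\tau:=\lfloor K/(2Q)\rfloor$ and call $\Reduce(X,D,\Phi)$. If $\tau=0$, return its result.
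\item Let $J$ be a list of $K/2$ indices that contains every trace mentioned by a deferred claim. Call \Batch\ on $X|_J$ and the conjunction of the deferred claims.
\item Normalise the conjunction of the two results as a claim about $X$, and return it.
\end{enumerate}
\medskip
$\Reduce(X,t,\Phi)$, where $X$ has $k$ rows and $\Phi$ is a claim about $\Tr_t(X)$:
\begin{enumerate}
\item Replace $\Phi$ by its normalisation. If $t=1$, return $\Phi$.
\item If $k\le\tau$, Verifier picks $r$ at random and Prover sends $v:=\ev_r(X)$. \emph{Defer} the claim ``$\ev_r(X^\circ)=v$ and $\Phi$ holds for $\Tr_t(X^\circ)$'', and return $\ev_r(X)=v$.
\item Let $\mu:=\min\{\lambda,t\}$, and let $M$ be the table of \emph{checkpoints}, whose $i$-th row is $\big(G^{t/\mu}(X_i),G^{2t/\mu}(X_i),\dots,G^{(\mu-1)t/\mu}(X_i)\big)$. If $k\le B$, Prover sends $M$. Otherwise it sends $g:=h(M)$.
\item Cut the rows of $(X\mid M)$ into pieces of $c$ bits, giving a table $X^+$ with $k\mu$ rows. Let $\Phi^+$ be the following claim about a table $U$ with $kt$ rows: ``$\Phi$ holds for $U$, and $U_{j+1}=G(U_j)$ whenever $t$ does not divide $j+1$''. Call $\Reduce(X^+,t/\mu,\Phi^+)$ and normalise the result as a claim about $(X\mid M)$. This gives claims $\ev_r(X)=v$ and $\ev_r(M)=v'$.
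\item If $k\le B$, Verifier rejects unless the table sent in step~3 evaluates to $v'$ at $r$. Return $\ev_r(X)=v$.
\item If $k>B$, open the sketch $(g,r,v')$, obtaining a list $I$ and a claim about $M|_I$. Since $M|_I$ is part of $\Tr_t(X|_I)$, this is a claim $\Phi'$ about $\Tr_t(X|_I)$. Call $\Reduce(X|_I,t,\Phi')$. Normalise the conjunction of the result and $\ev_r(X)=v$ as a claim about $X$, and return it.
\end{enumerate}
\end{minipage}}
\end{table}

\subsection{The interactive protocol is correct and efficient}

\subsubsection*{Size of the recursion.}
The shape of the recursion depends only on the parameters, not on the messages.

\begin{lem}\label{lem:size}
Step A makes at most $Q$ calls of \Reduce, nested to depth at most $2L+5$. The sum of $kt$ over these calls is at most $2(L+1)KD$.
\end{lem}
\begin{proof}
The call in step~4 keeps $kt$ and divides $t$ by $\min\{\lambda,t\}$. As $D\le\lambda^L$, this happens at most $L$ times along a path of the recursion. The call in step~6 divides $kt$ by $\lambda$.

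A call that gets past step~2 has $k>\tau$, and hence $k>K/(2Q)$. If it was reached through $j$ calls in step~6, then $K\lambda^{L-j}\ge kt>K/(2\lambda^4)$, and so $j\le L+4$. Thus the recursion is a binary tree of depth at most $2L+5$. It has fewer than $2^{2L+6}\le2^{4L}=Q$ nodes.

At most $\binom{i+j}{i}$ calls are reached through $i$ calls in step~4 and $j$ calls in step~6, and each of them has $kt=KD\lambda^{-j}$. Hence the sum is at most
\[ KD\sum_{i=0}^{L}\sum_{j\ge0}\binom{i+j}{i}\lambda^{-j}=KD\sum_{i=0}^{L}(1-1/\lambda)^{-(i+1)}\le2(L+1)KD, \]
because $(1-2^{-L})^{L+1}\ge1-(L+1)2^{-L}\ge1/2$ for $L\ge3$.
\end{proof}

We can now check that step~B is well defined. If $\tau=0$, nothing is deferred. Otherwise $Q\tau=K/2$. We reserve $\tau$ entries of $J$ for each deferring call and fill them with the traces that contain its positions. Unused entries are $0$. A position is computed in time $\Ot(1)$ by following the at most $2L+5$ calls above it, using Lemma~\ref{lem:open}(c). Each deferred claim reads at most $\tau D$ rows, so all of them together read at most $KD/2$. Their conjunction is therefore decided by a shallow program on $\Tr_D(X|_J)$, and it has length $\Ot(Q(B+c))$. The inner calls of \Batch\ keep the parameters $\lambda,Q,m,\eta,d,B$.

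\subsubsection*{Completeness.}

\begin{lem}\label{lem:complete}
If the claim given to \Batch\ is true and Prover is honest, then Verifier does not reject and the returned claim is true.
\end{lem}
\begin{proof}
In every call $X=X^\circ$ and $\Tr_{t/\mu}(X^+)=\Tr_t(X)$. So if $\Phi$ is true, then so are $\Phi^+$ and the claim deferred in step~2. Lemmas~\ref{lem:norm} and~\ref{lem:open}(a) preserve true claims, and the result follows by induction on the recursion.
\end{proof}

\subsubsection*{Probability of error.}
A checksum close to the truth determines a table of checkpoints, possibly a wrong one. We apply the induction hypothesis to that table. A checksum that is not close to the truth is exposed by the opening.

\begin{lem}\label{lem:reduce}
Fix any table $X_{\mathrm{top}}$, and thereby $X^\circ$ for all calls. Consider a call of \Reduce\ whose recursion tree has $q$ nodes. Let $X$ be any table, fixed before the call starts, such that $\Phi$ is false for $\Tr_t(X)$. With probability at least $1-q\eta$, Verifier rejects, or the returned claim is false for $X$, or a claim deferred during the call is false.
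\end{lem}
\begin{proof}
We use induction on $q$, and assume throughout that Verifier does not reject. After step~1, $\Phi$ is still false for $\Tr_t(X)$. This settles the case $t=1$, since $\Tr_1(X)=X$.

Suppose that the call ends in step~2. If $X=X^\circ$, the deferred claim is false. Otherwise $\ev_r(X)\ne\ev_r(X^\circ)$, except with negligible probability. Then $v$ differs from one of these values, so the returned claim or the deferred claim is false.

Now suppose that the call reaches step~3. Let $M_*$ be the true table of checkpoints of $X$. If $k\le B$, let $M_\dagger$ be the table that Prover sends. If $k>B$, let $M_\dagger$ be the table at distance at most $d$ from $M_*$ with checksum $g$. There is at most one, by Lemma~\ref{lem:checksum}. If there is none, then the sketch in step~6 is far from $M_*$, and we go directly to the last paragraph of the proof.

Form $X^+$ from $(X\mid M_\dagger)$. This table is fixed before step~4. We show that $\Phi^+$ is false for $U:=\Tr_{t/\mu}(X^+)$. The $i$-th block of $t$ rows of $U$ begins with $X_i$. So if the second part of $\Phi^+$ holds, then $U=\Tr_t(X)$, for which $\Phi$ is false.

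By the induction hypothesis and Lemma~\ref{lem:norm}, after step~4 some deferred claim is false, or $\ev_r(X)\ne v$, or $\ev_r(M_\dagger)\ne v'$. In the first case we are done. In the second case the returned claim is false, directly or by Lemma~\ref{lem:norm}. In the third case, if $k\le B$, Verifier rejects in step~5. If $k>B$, then the only table at distance at most $d$ from $M_*$ with checksum $g$ does not match the sketch, so the sketch is far from $M_*$.

It remains to treat a sketch that is far from $M_*$. By Lemma~\ref{lem:open}(b), except with probability $\eta$, the claim obtained in step~6 is false for $M_*|_I$. That is, $\Phi'$ is false for $\Tr_t(X|_I)$. By the induction hypothesis, a deferred claim is false or the result of the recursive call is false for $X|_I$. In the latter case the returned claim is false for $X$. The errors of the two recursive calls and of the opening add up to at most $q\eta$.
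\end{proof}

\begin{lem}\label{lem:sound}
\Batch\ has error at most $\varepsilon$.
\end{lem}
\begin{proof}
Let $\Phi$ be false for $\Tr_D(X)$. Apply Lemma~\ref{lem:reduce} to the call in step~A, with $X_{\mathrm{top}}:=X$. Except with probability $Q\eta$, Verifier rejects, or the result is false for $X$, or the claim passed on in step~B is false for $\Tr_D(X|_J)$. In the last case we use induction on $K$. Step~C preserves a false result of either call. There are at most $\log K+1\le m$ passes, so the error is at most $mQ\eta=\varepsilon$.
\end{proof}

\subsubsection*{Running times of Verifier and Prover.}

\begin{lem}\label{lem:time}
On an evaluation claim, \Batch\ takes Verifier time $\Ot(\lambda^{11}c/\varepsilon)$, and Prover time $\Ot(KDc+\lambda^{11}c/\varepsilon)$.
\end{lem}
\begin{proof}
Within \Reduce, tables have at most $\lambda c$ columns and $\Oh(ktc)$ bits. Apart from the claim given to the outermost call, claims have length $\Ot(B\lambda c)$. By Lemmas~\ref{lem:norm} and~\ref{lem:open}(c), a call without its subcalls costs Verifier $\Ot(B\lambda c)$ and Prover $\Ot(ktc+B\lambda c)$. Prover computes $\Tr_D(X)$ once and copies the tables of each call from it.

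By Lemma~\ref{lem:size}, a pass costs Verifier $\Ot(QB\lambda c)\subseteq\Ot(\lambda^{11}c/\varepsilon)$, which also pays for the conjunction in step~B. It costs Prover this amount plus $\Ot(KDc)$. There are at most $m\in\Ot(1)$ passes.
\end{proof}

Since $\lambda\le2^{\sqrt{\log D}+3}$, Lemmas~\ref{lem:complete}, \ref{lem:sound} and~\ref{lem:time} prove Proposition~\ref{prop:trace}.

\subsubsection*{From programs to traces.}
One application of $G$ will execute $S$ instructions. This spreads the cost of writing down a configuration over $S$ steps, and is the reason why Prover does not lose a factor $S$. The check uses the familiar sorting of memory accesses (see e.g.~\cite{BCGT13}).

\begin{lem}\label{lem:ram}
For every sequential program with $S$ words of memory there is a checkable function $G$ on rows of $c\in\Ot(S)$ bits such that every row contains a configuration, and $G$ advances it by $S$ instructions. Halted configurations do not change.
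\end{lem}
\begin{proof}
A row consists of the registers, the $S$ memory words, a log with $S$ entries, and padding. Every bit pattern is a configuration if we reduce addresses modulo $S$ and treat an invalid program counter as halted. The function $G$ ignores the old log and padding, and executes $S$ instructions. It outputs the new configuration, zero padding, and a log that gives for each instruction the registers before it and the word it read (zero if it read none).

To decide whether $y=G(x)$, check in parallel that the unused fields of $y$ are zero and that the first log entry of $y$ has the registers of $x$. Check that each instruction, applied to the logged word, produces the registers of the next entry, or those of $y$ for the last entry. Then list the cells of $x$ as writes at time $0$, the logged accesses, and the cells of $y$ as reads at time $S+1$. Sort the list by address and time, and check that every read has the value of the item before it. By induction on time, $G(x)$ is the only $y$ that passes.
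\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:main}.}
Let $G$ be the function of Lemma~\ref{lem:ram} for \Local. We represent the state of the algorithm by a table $W$ with $N$ rows, one configuration per record. A global macrostep applies \Global\ to the records and resets the registers, which is a shallow operation on $W$.

The executions of \Local\ may have very different lengths, and Prover cannot afford to pad them all to the longest. We therefore divide a local macrostep into phases $j=1,\dots,\lceil\log(D+1)\rceil$. Phase $j$ has a parameter $K_j\le N$, which is a power of two, or $0$ if the phase is skipped. It collects the first $K_j$ rows that are still running into a table $X(W)$, padding with halted rows if necessary. It then replaces each collected row of $W$ by the last row of its trace in $U:=\Tr_{2^j}(X(W))$. The table $X(W)$ is computed by a shallow program from $W$, and the next state by a shallow program from $W$ and $U$.

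\medskip\noindent\textit{Protocol.}
Prover announces $w,N,S,R,D$ and the numbers $K_j$ for all rounds. Verifier checks that $N,S,R,D\le 2^w$ and that $\varphi$ fits into the memory. These values determine a sequence of states. Verifier begins with the claim that the last state is accepting, and goes through the sequence backwards.
\begin{itemize}
\item At the end of a local macrostep, it adds the condition that all rows have halted, and normalises.
\item At a phase, the current claim is a claim about $W$ and $U$. The parties normalise it. They reduce the claim about $U$ to one about $X(W)$ by Proposition~\ref{prop:trace}, with $\varepsilon:=1/(4R\lceil\log(D+1)\rceil)$. They then normalise the conjunction of the two remaining claims as a claim about $W$.
\item At a global macrostep, the current claim is a claim about the preceding state, and the parties normalise it.
\end{itemize}
Verifier ends with an evaluation claim about the initial state. Only the bits of $\varphi$ are nonzero there, so it checks this claim itself in time $\Ot(n+S)$.

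\medskip\noindent\textit{Completeness.}
The honest Prover lets $K_j$ be the number of running rows, rounded up to a power of two, or $0$ if there are none. The last phase alone executes $(2^j-1)S\ge DS$ instructions, so all rows halt. All claims are then true, and Verifier accepts.

\medskip\noindent\textit{Soundness.}
Let $\varphi$ be satisfiable. Whatever Prover announces, either some local macrostep ends with a running row, or the states follow a run of the algorithm, which does not accept. So at some point Verifier holds a false claim. If no reduction errs, Verifier rejects, at the latest in its final check. The applications of Proposition~\ref{prop:trace} err with total probability at most $1/4$, and the negligible events contribute at most $1/4$.

\medskip\noindent\textit{Verifier's running time.}
There are $\Ot(R)$ phases, each with traces of length at most $4D$. By Proposition~\ref{prop:trace}, each takes time $\Ot(RS\,2^{\Oh(\sqrt{\log D})})$. The $\Ot(R)$ other normalisations take time $\Ot(S)$ each.

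\medskip\noindent\textit{Prover's running time.}
Let $T'$ be $NS$ plus the number of instructions that \Local\ executes in a given round. A row that is running at the start of phase $j\ge2$ has already executed at least $(2^{j-1}-1)S\ge2^{j-2}S$ instructions. As $K_j$ is at most twice the number of such rows, $K_j2^jS\le8T'$. This also holds for $j=1$, since $K_1\le N$. So the round costs Prover $\Ot(T')$, plus Verifier's time for the round. The sum over all rounds is $\Ot(T+V)$. \qed

\section{Interactive Proof Systems for DPLL, Resolution and CDCL}\label{sec:apps}

For $D\le n^{\Oh(\log n)}$ we have $2^{\Oh(\sqrt{\log D})}\le\poly(n)$. This gives a criterion for competitive protocols.

\begin{cor}\label{cor:poly}
Let $\Alg$ be an algorithm for UNSAT with running time $T(\varphi)$. Suppose that a sound round-based algorithm accepts every unsatisfiable $\varphi$ with $w,R,S\le\poly(n)$, latency $n^{\Oh(\log n)}$ and work at most $\poly(n)\,T(\varphi)\le2^w$, for parameters that can be computed in time $\poly(n)\,T(\varphi)$. Then there is a protocol competitive with $\Alg$.
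\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main}. Verifier rejects at once if the announced $w,R,S,D$ exceed these bounds, so it runs in polynomial time against every Prover.
\end{proof}

\subsection{DPLL and cube-and-conquer}

\begin{defi}
A \emph{splitting algorithm} is given by a deterministic \emph{node procedure}. The procedure receives $\varphi$, a partial assignment, and a string of polynomial length inherited from the parent node. Either it reports correctly whether $\varphi$ is satisfiable under the assignment, or it selects an unassigned variable and one string for each of its two values. The algorithm explores the resulting binary tree from the empty assignment, and stops early only if some node reports ``satisfiable''.
\end{defi}

DPLL~\cite{DLL62} is a splitting algorithm with a polynomial-time node procedure. The procedure may perform unit propagation, pure-literal elimination and look-ahead, and may choose its variable by any rule that depends on the current branch. In cube-and-conquer~\cite{HKWB11}, the node procedure may also run a CDCL solver. It may split further if a time budget runs out, and pass learned clauses to its children. What the definition excludes is a flow of information from one subtree to its sibling, as in backjumping across nodes.

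\begin{thm}\label{thm:split}
Every splitting algorithm whose node procedure uses polynomial space and time $n^{\Oh(\log n)}$ has a competitive protocol. In particular, DPLL has one.
\end{thm}
\begin{proof}
On an unsatisfiable formula the algorithm visits the whole tree, so the order of the visits does not affect its cost. We use one round per level. \Global\ gives each open node a record with a copy of $\varphi$, by compaction, and \Local\ runs the node procedure. A last round accepts if no node is open, none has reported ``satisfiable'', and no resource bound has been exceeded. This algorithm is sound.

The tree has depth at most $n$, so $R=n+2$ suffices, and $S,w\le\poly(n)$. Let $N$ be the number of nodes, rounded up to a power of two. The work is at most $\poly(n)\,N$ plus the time spent in the node procedure, which is $\poly(n)\,T(\varphi)$. Now apply Corollary~\ref{cor:poly}.
\end{proof}

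The workers may also exchange learned clauses at polynomially many synchronisation points, provided that the exchange is a shallow operation. It then becomes part of \Global.

\subsection{Resolution procedures}

We consider two procedures on sets of clauses, both of which delete tautologies and duplicates. The \emph{Davis-Putnam procedure} takes the variables in turn, and replaces the clauses containing the variable by all their resolvents on it. \emph{Level saturation} repeatedly examines all pairs of known clauses and adds their resolvents, until a completed level contains the empty clause or brings nothing new.

\begin{thm}
Both procedures have competitive protocols.
\end{thm}
\begin{proof}
We store one clause per record, with $w\le\poly(n)$, and let \Local\ do nothing. To eliminate a variable, \Global\ sorts the clauses by the sign of the variable. It assigns a record to each pair of a positive and a negative clause, and forms their resolvent there. A second sort and a compaction delete the unwanted clauses. A level of saturation is computed in the same way, with one record for each pair of clauses and each variable. In both cases $N\le\poly(n)\,T(\varphi)$ records suffice, and the run accepts if it derives the empty clause.

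Davis-Putnam eliminates at most $n$ variables. Saturation needs at most $n$ levels on an unsatisfiable formula, since a decision tree that queries all variables yields a refutation of depth at most $n$. So $R\in\Oh(n)$, and Corollary~\ref{cor:poly} applies.
\end{proof}

The variant in~\cite{CEKK26} computes the same clauses as our Davis-Putnam procedure, but with multiplicities. Our protocol is therefore competitive with that variant too.

\subsection{CDCL and other sequential algorithms}

\begin{thm}\label{thm:seq}
Let $\Alg$ be any deterministic sequential algorithm for UNSAT. There is a public-coin protocol with soundness error $1/2$ and the following running times. If $\Alg$ refutes $\varphi$ in $T$ steps with $S\le T$ words of memory, including the input, then Prover runs in time $\Ot(T)$ and Verifier in time $\Ot(S)\cdot2^{\Oh(\sqrt{\log T})}$.
\end{thm}
\begin{proof}
Apply Theorem~\ref{thm:main} with $N=R=1$, where \Local\ runs $\Alg$ and rejects if it exceeds its memory. The work is $\Oh(T)$ and $D\in\Oh(T/S)$. As $n\le Sw$, Verifier runs in time $V\in\Ot(S\,2^{\Oh(\sqrt{\log D})})$. Since $2^{\Oh(\sqrt{\log D})}\subseteq\Oh(D)$, we have $V\in\Ot(T)$, and so Prover runs in time $\Ot(T)$.
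\end{proof}

For $w\in\Oh(\log T)$ the hidden factors are polylogarithmic in $T$. Neither this proof nor that of Theorem~\ref{thm:main} uses any property of UNSAT, so both theorems hold for arbitrary languages.

Theorem~\ref{thm:seq} gives a competitive Prover for every CDCL solver with a fixed random seed, whatever its rules for branching, learning, backjumping, restarts and clause deletion. Verifier's time depends on the size of the clause database rather than on the length of the refutation. If the database has polynomial size, Verifier needs time $\poly(n)\,T^{o(1)}$, and polynomial time as long as $T\le n^{\Oh(\log n)}$. If the solver's memory is $\poly(n)\sqrt T$, Verifier needs time $\poly(n)\,T^{1/2+o(1)}$.

\begin{rem}
The protocols establish that a given program accepts $\varphi$. To avoid trusting the solver's code, apply them to the solver combined with a proof checker that reads clause additions and deletions as they are produced, in memory that the solver cannot write. Soundness then depends on the checker, and not on the solver.
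\end{rem}

\section{Conclusions}\label{sec:concl}

We have obtained competitive protocols from the shape of a computation, without designing an arithmetisation for each algorithm. They have a polynomial Verifier for DPLL, for two resolution procedures, and for cube-and-conquer with bounded workers. For an arbitrary sequential solver, Prover is quasi-linear, and Verifier's time is the solver's memory times $2^{\Oh(\sqrt{\log T})}$, up to polylogarithmic factors.

One would like a polynomial Verifier together with a competitive Prover for every run of CDCL, and we have not proved this. Two factors separate Theorem~\ref{thm:seq} from that goal. Removing the factor $2^{\Oh(\sqrt{\log T})}$ for arbitrary programs would prove the doubly efficient version of $\mathsf{IP}=\mathsf{PSPACE}$ that is left open in~\cite{CHKX26}. Removing the factor $S$ as well would give $\mathsf{EXP}=\mathsf{PSPACE}$. So a protocol for unrestricted CDCL will probably have to use the structure of resolution. Our soundness proof also relies on a deterministic computation against which checksums are compared. Whether a single Prover can certify an arbitrary given refutation with small overhead, as two provers can~\cite{CKPE26}, remains open.

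\begin{thebibliography}{HKWB11}
\small
\bibitem[Bat68]{Bat68} K.~E. Batcher. Sorting networks and their applications. In \emph{AFIPS Spring Joint Computer Conference}, 1968.

\bibitem[BCGT13]{BCGT13} E.~Ben-Sasson, A.~Chiesa, D.~Genkin, and E.~Tromer. Fast reductions from RAMs to delegatable succinct constraint satisfaction problems. In \emph{ITCS}, 2013.

\bibitem[BGHK25]{BGHK25} B.~Berger, R.~Goyal, M.~M. Hong, and Y.~T. Kalai. Efficiently batching unambiguous interactive proofs. In \emph{FOCS}, 2025. arXiv:2510.19075.

\bibitem[CCEM23]{CCEM23} E.~Couillard, P.~Czerner, J.~Esparza, and R.~Majumdar. Making $\mathsf{IP}=\mathsf{PSPACE}$ practical: Efficient interactive protocols for BDD algorithms. In \emph{CAV}, 2023.

\bibitem[CEKK26]{CEKK26} P.~Czerner, J.~Esparza, V.~Krasotin, and A.~Krauss. A resolution-based interactive proof system for UNSAT. \emph{Log. Methods Comput. Sci.}, 22(2), 2026. arXiv:2401.14996.

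\bibitem[CHKX26]{CHKX26} L.~Chen, M.~M. Hong, Y.~T. Kalai, and Z.~Xi. Towards a doubly efficient $\mathsf{IP}=\mathsf{PSPACE}$. arXiv:2606.21799, 2026.

\bibitem[CK91]{CK91} D.~G. Cantor and E.~Kaltofen. On fast multiplication of polynomials over arbitrary algebras. \emph{Acta Informatica}, 28(7):693--701, 1991.

\bibitem[CKPE26]{CKPE26} P.~Czerner, A.~Krauss, J.~Pietsch, and J.~Esparza. A multi-prover interactive protocol for certification of resolution refutations. arXiv:2611.14783, 2026.

\bibitem[CMT12]{CMT12} G.~Cormode, M.~Mitzenmacher, and J.~Thaler. Practical verified computation with streaming interactive proofs. In \emph{ITCS}, 2012.

\bibitem[DLL62]{DLL62} M.~Davis, G.~Logemann, and D.~Loveland. A machine program for theorem-proving. \emph{Commun. ACM}, 5(7):394--397, 1962.

\bibitem[GKR15]{GKR15} S.~Goldwasser, Y.~T. Kalai, and G.~N. Rothblum. Delegating computation: Interactive proofs for muggles. \emph{J. ACM}, 62(4), 2015.

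\bibitem[HKWB11]{HKWB11} M.~J.~H. Heule, O.~Kullmann, S.~Wieringa, and A.~Biere. Cube and conquer: Guiding CDCL SAT solvers by lookaheads. In \emph{Haifa Verification Conference}, 2011.

\bibitem[Kat26]{Kat26} G.~Katz. Succinct certificates for Boolean unsatisfiability: Tiny LRAT proofs using STARKs. arXiv:2612.12743, 2026.

\bibitem[LFKN92]{LFKN92} C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. \emph{J. ACM}, 39(4):859--868, 1992.

\bibitem[NS81]{NS81} D.~Nassimi and S.~Sahni. Data broadcasting in SIMD computers. \emph{IEEE Trans. Computers}, C-30(2):101--107, 1981.

\bibitem[RR20]{RR20} G.~N. Rothblum and R.~D. Rothblum. Batch verification and proofs of proximity with polylog overhead. In \emph{TCC}, 2020.

\bibitem[RRR16]{RRR16} O.~Reingold, G.~N. Rothblum, and R.~D. Rothblum. Constant-round interactive proofs for delegating computation. In \emph{STOC}, 2016.

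\bibitem[RVW13]{RVW13} G.~N. Rothblum, S.~Vadhan, and A.~Wigderson. Interactive proofs of proximity: Delegating computation in sublinear time. In \emph{STOC}, 2013.

\bibitem[Sha92]{Sha92} A.~Shamir. $\mathsf{IP}=\mathsf{PSPACE}$. \emph{J. ACM}, 39(4):869--877, 1992.

\bibitem[Tha13]{Tha13} J.~Thaler. Time-optimal interactive proofs for circuit evaluation. In \emph{CRYPTO}, 2013. arXiv:1304.3812.
\end{thebibliography}

\end{document}
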